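\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title{Renormalized area and uniqueness \\ of minimal surfaces in hyperbolic $3$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\Area}{\mathrm{Area}\,}
\newcommand{\wh}{\widehat}

\begin{document}

\maketitle

\begin{abstract}
We find the optimal bound on renormalized area which forces uniqueness in the asymptotic Plateau problem in
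$\HH^3$. There is a constant $\calA_*$, with $-9\pi/2 \leq \calA_* < -4\pi$, such that every complete immersed
minimal disc with renormalized area at least $\calA_*$ is properly embedded and area minimizing, and is the only
minimal surface, of any topological type, with its asymptotic boundary. The constant is the renormalized area
of a hyperbolic analogue of Enneper's surface; stability, area minimization and uniqueness all fail just below it.
This is a sharp version at infinity of Nitsche's $4\pi$ theorem. The main ingredient is an optimal stability
criterion, obtained by symmetrizing in the flat metric of the Hopf differential and solving the resulting
control problem. The same method gives a sharp curvature estimate.
\end{abstract}

\section{Introduction}
Every Jordan curve $\gamma$ in the sphere at infinity of $\HH^3$ bounds a complete area minimizing surface, by
the work of Anderson \cite{An1}, \cite{An2}. It may bound many other minimal surfaces, and a basic problem is to
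decide when it does not. Uniqueness is known for star-shaped curves \cite{HL}, and for curves of finite width
which bound a minimal surface with principal curvatures in $[-1,1]$. The second result, due to Huang, Lowe and
Seppi \cite{HLS}, goes back to Uhlenbeck \cite{Uh} and covers quasicircles close to a round circle \cite{Se}.

In $\RR^3$ there is a criterion of a different kind, which involves only an integral. Nitsche \cite{Ni2} proved
that an analytic Jordan curve of total curvature at most $4\pi$ bounds exactly one minimal disc. This was extended
to curves in the interior of $\HH^3$ by Li-Jost \cite{LJ}, and recently to a class of negatively curved balls by
Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS}. Total curvature has no meaning in the conformal geometry of the
sphere at infinity, and these last authors ask what condition should replace it there. We show that in $\HH^3$
the renormalized area provides such a condition, and we determine the best constant.

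The renormalized area $\calA(Y)$ of a minimal surface $Y$ is the finite part in the expansion of its
area near infinity \cite{GW}. Let $\pm\kappa$, $\kappa \geq 0$, be the principal curvatures. Alexakis and Mazzeo
\cite{AM} proved that if $Y$ is properly embedded and $\calC^{3,\alpha}$ up to the sphere at infinity, then
\begin{equation}
\calA(Y) = -2\pi\chi(Y) - m(Y), \qquad m(Y) := \int_Y \kappa^2\, dA.
\label{eq:AM}
\end{equation}
By a {\it minimal disc} we always mean a complete, simply connected, immersed minimal surface in $\HH^3$. We assume
nothing about its behaviour at infinity, and take (\ref{eq:AM}) as the definition of $\calA$. Bishop \cite{Bi} has
shown that the curves corresponding to finite renormalized area are the Weil--Petersson curves.

The extremal objects are the following. For each $a > 0$ there is a minimal disc $E_a$ whose metric is rotationally
symmetric, whose Hopf differential is a constant multiple of $dz^2$, and which has $\kappa = a$ at its centre. It is
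determined by a radial solution of the cosh-Gordon equation, and as $a \to \infty$ it converges after rescaling to
Enneper's surface. We shall see that there is a number $a_*$ such that $E_a$ is strictly stable for $a < a_*$
and unstable for $a > a_*$. Set $E_* = E_{a_*}$ and $\calA_* = \calA(E_*)$. We prove that
\begin{equation}
-\tfrac{9}{2}\pi \leq \calA_* < -4\pi.
\label{eq:bounds}
\end{equation}
Numerically, $a_* \approx 3.1$ and $\calA_* \approx -4.24\,\pi$; these values are not used below.

\begin{theorem}
\label{th:main}
Let $D$ be a minimal disc with $\calA(D) \geq \calA_*$. Then $D$ is properly embedded and area minimizing, and its
asymptotic boundary $\gamma$ is a Jordan curve. Every properly immersed minimal surface in $\HH^3$ whose
limit set is contained in $\gamma$ has image $D$.

The constant is optimal. For $a > a_*$ close to $a_*$, the asymptotic boundary of the unstable disc $E_a$ is a Jordan
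curve which also bounds two distinct area minimizing discs, and the renormalized areas of all three tend to $\calA_*$
as $a \searrow a_*$.
\end{theorem}

The competing surfaces here may have any topology, and need not be stable or regular at infinity. The theorem
gives criteria which refer only to the curve.

\begin{corollary}
\label{co:curve}
A Jordan curve $\gamma \subset \del \HH^3$ bounds exactly one minimal surface, an area minimizing disc, in each of the
following cases:
\begin{itemize}
\item[i)] $\gamma$ is $\calC^{3,\alpha}$, and the renormalized area $\underline{\calA}(\gamma)$ of its area minimizing
surfaces is at least $\calA_*$;
\item[ii)] $\gamma$ has Loewner energy at most $6$.
\end{itemize}
\end{corollary}

Nitsche's theorem rests on the fact that a minimal disc in $\RR^3$ with $\int |K| < 2\pi$ is stable, see Barbosa and
do Carmo \cite{BdC1}. Their criterion in $\HH^3$ \cite{BdC2} also involves $\int |K|$, which is infinite on every
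complete minimal surface. The analytic core of this paper is the sharp result for complete discs.

\begin{theorem}
\label{th:stab}
A minimal disc with $\calA(D) \geq \calA_*$ is either strictly stable or congruent to $E_*$.
\end{theorem}

The same method shows that the $E_a$ are extremal for the pointwise size of the curvature.

\begin{theorem}
\label{th:curv}
If $D$ is a minimal disc with finite renormalized area and $\max \kappa = a > 0$, then $\calA(D) \leq \calA(E_a)$.
\end{theorem}

Since $\calA(E_a) \to -6\pi$ as $a \to \infty$, this gives the best possible curvature bound for the discs with
$\calA \geq c$, for each $c \in (-6\pi,-2\pi)$.

There is a physical interpretation of these results. In the AdS/CFT correspondence, $\underline{\calA}(\gamma)$ computes
the expectation of a Wilson loop \cite{Mal} and the universal part of the entanglement entropy of the region enclosed by
$\gamma$ \cite{RT}. A curve with two area minimizing surfaces is a point of phase transition. The classical example,
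due to Gross and Ooguri \cite{GO}, see also \cite{Za}, is a pair of circles, and has $\underline{\calA} = -4\pi$. For a
single loop, $\underline{\calA}$ has its maximum $-2\pi$ at the round circle, and Theorem \ref{th:main} identifies $\calA_*$
as the exact level at which transitions begin.

Let us describe the proofs. The usual approach to stability is to symmetrize in a conformal metric with an upper
curvature bound and to compare with a sphere. We use instead the flat metric $\kappa g$, for which the concentric discs
in $E_a$ are isoperimetric. Rearranging $\log\kappa$, as is done for Liouville equations by Bandle \cite{Ba} and Suzuki
\cite{Su}, turns the Gauss equation into a differential inequality in one variable. Because the nonlinearity is not
monotone, we treat the defect in this inequality as a control, and show by a multiplier argument of Pontryagin type
that the optimal defect is zero.

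For uniqueness we follow Nitsche in using a continuity method, deforming $D$ to a plane by scaling its Hopf differential
as in \cite{Uh}. At the first moment when a second minimal surface appears, $D$ is still area minimizing, and an argument
of Meeks and Yau \cite{MY}, adapted to the asymptotic problem in \cite{HLS}, produces a second disc. By (\ref{eq:AM}),
this disc has no more total curvature than $D$. It is therefore strictly stable, and so must have existed earlier.

The paper is organized as follows. In \S 2 we review the Gauss equation and construct the $E_a$. The one-dimensional
problem is solved in \S 3, and Theorems \ref{th:stab} and \ref{th:curv} are deduced in \S 4. In \S 5 we study minimal
surfaces which have the same asymptotic boundary as a given disc, and \S 6 contains the proofs of Theorem \ref{th:main}
and its corollary.

\section{Geometric and analytic preliminaries}

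\subsection{Minimal discs and the Gauss equation}
A minimal disc has Gauss curvature $K = -1-\kappa^2$, so it is given by a conformal immersion $X$ of the unit disc $\DD$.
Write its metric as $g = e^{2v}g_0$, where $g_0$ is the Poincar\'e metric. The second fundamental form is the real part
of a holomorphic quadratic differential $q$. With $|q|$ denoting the ratio of the modulus of $q$ to $g_0$, we have
$\kappa = |q|e^{-2v}$ and
\begin{equation}
\Delta_0 v = e^{2v} - 1 + |q|^2 e^{-2v}.
\label{eq:gauss}
\end{equation}
Conversely, by Bonnet's theorem a bounded solution of (\ref{eq:gauss}) determines a minimal disc, which we normalize by
fixing a frame at $z = 0$. Away from the zeros of $q$,
\begin{equation}
\Delta_g \log\kappa = 2K = -2(1+\kappa^2).
\label{eq:simons}
\end{equation}

We call $D$ {\it tame} if $v$ is bounded and $|q| \to 0$ at $\del \DD$. If $m(D) < \infty$, then $\kappa \to 0$ at infinity
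\cite{Ol}, \cite{BdCS}. The Ahlfors--Yau Schwarz lemma \cite{Ya} gives $-\frac12\log(1+\max\kappa^2) \leq v \leq 0$, so $D$
is tame. We say that $D_j \to D$ {\it tamely} if these discs are tame, $|q_j - q| \to 0$ uniformly, and the $v_j$ are
uniformly bounded and converge locally to $v$. If we recentre the $v_j$ at points tending to $\del\DD$, any limit solves
(\ref{eq:gauss}) with $q = 0$, and so vanishes by the Schwarz lemma. Together with interior estimates, this shows that $v$
and its derivatives tend to zero at infinity, and that tame convergence is uniform on $(\DD,g_0)$ with all derivatives.

The Jacobi operator is $L = \Delta_g + 2\kappa^2 - 2$, with quadratic form
\begin{equation}
I_D(\phi) = \int_\DD \left( |\nabla\phi|_0^2 + 2(e^{2v} - |q|^2e^{-2v})\phi^2 \right) dA_0.
\label{eq:index}
\end{equation}
Let $\mu(D)$ be the bottom of the spectrum of $-L$. We call $D$ stable, strictly stable or marginal according as
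$\mu \geq 0$, $\mu > 0$ or $\mu = 0$. Clearly $\mu$ is continuous under tame convergence.

Let $D$ be tame and let $r$ be the $g_0$-distance from the origin. For large $r$,
\begin{equation}
L\,1 \leq -1, \qquad L\, e^{-3r/2} \leq -e^{-3r/2}.
\label{eq:barrier}
\end{equation}
By the maximum principle, a bounded function with $L\phi \geq 0$ near infinity satisfies $\phi \leq Ce^{-3r/2}$. Since circles
have length $\calO(e^r)$, this decay justifies the integrations by parts below. The essential spectrum of $-L$ lies in
$[2,\infty)$, so if $\mu \leq 0$ there is a positive ground state, and it is $\calO(e^{-3r/2})$. If $\mu > 0$, then $L$ is an
isomorphism $\calC^{2,\alpha} \to \calC^{0,\alpha}$ between the uniform H\"older spaces of $(D,g)$. Indeed, it is a compact
perturbation of $\Delta_g - 2$, and bounded solutions of $L\phi = 0$ lie in $L^2$.

\begin{lemma}
\label{le:path}
Let $D$ be tame and stable, with data $(q,v)$. Then $v$ is the largest bounded solution of (\ref{eq:gauss}). There is a tamely
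continuous family $D_t$, $0 \leq t \leq 1$, with differentials $tq$, such that $D_0$ is a plane, $D_1 = D$, $D_t$ is strictly
stable for $t < 1$, and $m(D_t) \leq t^2 m(D)$.
\end{lemma}
\begin{proof}
For the equation with differential $tq$, the function $v$ is a subsolution, and $0$ is a supersolution lying above all bounded
solutions. Hence there is a largest bounded solution $v_t$, and $v \leq v_t \leq 0$.

Let $v' \geq v$ be any bounded solution of this equation, and $L'$ its Jacobi operator. By (\ref{eq:index}), $v'$ is stable. The
right side of (\ref{eq:gauss}) is strictly convex in $v$, so $\phi = v_t - v' \geq 0$ satisfies $L'\phi \geq 0$, strictly where
$\phi > 0$. Thus $\phi$ decays, and $\int \phi L'\phi > 0$ unless $\phi = 0$. Stability forces $v' = v_t$. In particular $v_1 = v$,
and this uniqueness together with elliptic compactness gives continuity in $t$.

If $q \neq 0$ and $D_t$ were marginal for some $t < 1$, its ground state would make (\ref{eq:index}) negative for $D$. Finally,
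$m(D_t) = t^2\int |q|^2e^{-2v_t}\,dA_0 \leq t^2m(D)$.
\end{proof}

\subsection{The hyperbolic Enneper discs}
Let $w(s)$ be the solution of
\begin{equation}
(sw')' = -2\cosh w, \qquad w(0) = \log a,
\label{eq:radial}
\end{equation}
which is regular at $s = 0$, on its maximal interval $[0,\sigma_a)$. In terms of $x = \log s$ and $\omega = x - w$ the equation
reads $\omega_{xx} = e^\omega + e^{2x-\omega}$, with $\omega_x \geq 1$. The quantity $\omega_x^2 - 2e^\omega$ tends to $1$ as
$x \to -\infty$ and has derivative $2\omega_x e^{2x-\omega} > 0$. Hence $\sigma_a < \infty$, this quantity stays bounded, and
$e^\omega \sim 2(\log\sigma_a - x)^{-2}$ as $s \to \sigma_a$. These estimates are locally uniform in $a$, and show that $\sigma_a$
is continuous.

Put $s = \sigma_a|z|^2$ and define $E_a$ by
\[
g = 2\sigma_a e^{-w}|dz|^2, \qquad q = 2\sigma_a\, dz^2.
\]
Then $\kappa = e^w$, equation (\ref{eq:radial}) is the Gauss equation, and $g/g_0 \to 1$ at $\del\DD$. Thus the $E_a$ form a tamely
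continuous family. Since $\kappa = \calO(e^{-2r})$, $m(E_a)$ is finite and continuous in $a$.

The rotation $z \mapsto iz$ preserves $g$ and changes the sign of $q$. It is therefore induced by an isometry $\Phi_0$ of $\HH^3$
which preserves $E_a$ and reverses its unit normal. This isometry is a quarter turn composed with a reflection, and its only fixed
point is the centre $X(0)$.

\section{A one-dimensional extremal problem}

\subsection{Profiles}
Given a locally Lipschitz function $w$ on $[0,\sigma]$ or $[0,\sigma)$, set
\[
\kappa = e^w, \qquad M(s) = \int_0^s \kappa, \qquad N(s) = \int_0^s \kappa^{-1}, \qquad T = M+N, \qquad y = s\kappa.
\]
We call $w$ a {\it profile} if
\begin{equation}
0 \leq -sw' \leq T \quad \mbox{a.e.},
\label{eq:profile}
\end{equation}
and we call it {\it exact} if $-sw' = T$. The exact profiles are the solutions of (\ref{eq:radial}). Define also
\[
I(w,\psi) = \int_0^\sigma \left( s\psi'^2 - (\kappa - \kappa^{-1})\psi^2 \right) ds,
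\]
with Euler--Lagrange equation
\begin{equation}
(s\psi')' + (\kappa - \kappa^{-1})\psi = 0.
\label{eq:jacobi}
\end{equation}
On $E_a$, the numbers $2\pi M$ and $2\pi N$ are the integrals of $\kappa^2$ and $1$ over a concentric disc, and
$I_{E_a}(\psi) = 4\pi I(w,\psi)$ for radial $\psi$.

We shall use the following observation twice. Suppose $\psi > 0$ solves (\ref{eq:jacobi}), $s\psi'$ vanishes at both ends of the
interval, and $\kappa < 1$ near $\sigma$. Then
\[
s\psi' = -\int_0^s (\kappa - \kappa^{-1})\psi = \int_s^\sigma (\kappa - \kappa^{-1})\psi,
\]
and since $\kappa$ is nonincreasing it follows that
\begin{equation}
\psi' < 0 \quad \mbox{on } (0,\sigma).
\label{eq:decr}
\end{equation}

\begin{lemma}
\label{le:exact}
An exact profile satisfies $M < 2$ and
\begin{equation}
T^2 = 2s\kappa^{-1} - 2y + 2(M-N), \qquad y \geq (1 - \tfrac12 M)(M-N).
\label{eq:exact}
\end{equation}
If $M(\sigma) > 5/4$, then $I(w,\phi) < 0$ for $\phi = 1 - M/M(\sigma)$.
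\end{lemma}
\begin{proof}
The identity is checked by differentiation. Now use $M$ as the independent variable. We have $y_M = 1 - M - N$, so
\[
y = M - \tfrac12 M^2 - J, \qquad J := \int_0^M N\, dM.
\]
Hence $M < 2$ and $y \leq \frac12 M(2-M)$. Since $N_M = \kappa^{-2}$, we get $N_{MM}/N_M = 2T/y \geq 4/(2-M)$, that is,
$((2-M)N_M)_M \geq 3N_M$. Integrating gives $(2-M)N_M \geq 3N$, or $((2-M)N)_M \geq 2N$. Integrating again gives
$(2-M)N \geq 2J$, which is the inequality in (\ref{eq:exact}).

Write $M_1 = M(\sigma)$. Since $N$ is convex in $M$, the ratio $J/M^2$ is nondecreasing, and $J(M_1) \leq \frac12 M_1(2-M_1)$.
Integrating by parts,
\begin{multline*}
I(w,\phi) = \int_0^{M_1} \left( y\phi_M^2 + (N_M - 1)\phi^2 \right) dM
= \frac{1-M_1}{2} + \frac{1}{M_1^2}\int_0^{M_1} J\, dM \\
\leq \frac{1-M_1}{2} + \frac{2-M_1}{6} = \frac{5-4M_1}{6}.
\end{multline*}
\end{proof}

\begin{proposition}
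\label{pr:astar}
There is exactly one $a_*$ for which $E_{a_*}$ is marginal. The disc $E_a$ is strictly stable for $a < a_*$ and unstable for
$a > a_*$. Moreover $M_* := m(E_*)/2\pi$ satisfies $1 < M_* \leq 5/4$, and $m(E_a) \to 4\pi$ as $a \to \infty$.
\end{proposition}
\begin{proof}
As $a \to \infty$, the functions $a^{-1}\kappa(s/a)$ converge locally to $(1+s/2)^{-2}$, whose integral is $2$. Since $M < 2$, this
gives $m(E_a) \to 4\pi$, and by Lemma \ref{le:exact}, $E_a$ is unstable for large $a$. It is strictly stable for $a < 1$, so some
$E_a$ is marginal.

Suppose $E_a$ and $E_b$ are both marginal, with $t = \sigma_a/\sigma_b \leq 1$. By Lemma \ref{le:path}, a stable disc is determined
by its differential, so $E_a = (E_b)_t$. This is strictly stable unless $t = 1$; hence $a = b$. The sign of $\mu(E_a)$ is now determined
by continuity, and Lemma \ref{le:exact} gives $M_* \leq 5/4$.

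Finally, let $\psi$ be the ground state of $E_*$. It is radial, and decreasing by (\ref{eq:decr}). The operator in (\ref{eq:jacobi})
sends $1-M$ to $-((1-M)N)'$. Pairing with $\psi$ gives $\int (1-M)N\psi'\, ds = 0$, so $M$ must exceed $1$ somewhere.
\end{proof}

Since $\calA_* = -2\pi(1+M_*)$, this proves (\ref{eq:bounds}).

\subsection{Optimal profiles are exact}
To avoid the singular endpoint we first solve a truncated problem. Fix $\ell \geq 3$. Let $\calP_\ell$ be the set of profiles on compact
intervals $[0,\sigma]$, $\sigma$ arbitrary, such that $T(\sigma) \geq \ell$ and $I(w,\psi) \leq 0$ for some $\psi \neq 0$. No boundary
condition is imposed on $\psi$, so the second requirement says that the first Neumann eigenvalue of a radial Schr\"odinger operator on a
Euclidean disc is nonpositive.

\begin{proposition}
\label{pr:control}
The minimum of $M(\sigma)$ over $\calP_\ell$ is attained. Any minimizer is exact, has $0 \leq w(0) \leq 10$, and carries a positive decreasing
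solution of (\ref{eq:jacobi}) which is regular at $0$.
\end{proposition}

\begin{proof}
{\it Step 1: existence.} A truncation of the profile of $E_*$ lies in $\calP_\ell$, since its ground state gives $I = \sigma\psi\psi'(\sigma) < 0$.
We may therefore restrict to profiles with $M \leq 5/4$. At the point where $T = \ell$ we then have $N > M$, and hence $\kappa < 1$. Discarding the
interval beyond this point lowers $M$ and does not increase $I$, so we may assume that $T(\sigma) = \ell$. Then $\sigma \leq \ell/2$ and $\kappa(\sigma) < 1$.

The condition on $I$ forces $w(0) \geq 0$. On the initial interval where $\kappa \geq 2$ we have $T \leq 5M/4$, and $y_M \geq 1 - T$ gives $y \geq M/5$.
Thus $-w_M \leq T/y \leq 7$ there, so that $w(0) \leq 10$. Next, $T/s$ is bounded as long as $w \geq -1$, hence on an interval of definite length, and
afterwards it is bounded because $T \leq \ell$. So these profiles are uniformly bounded and Lipschitz, and $\sigma$ is bounded below. The constraints
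are closed under uniform convergence, and a minimizer exists.

\medskip
{\it Step 2: multipliers.} Let $w$ be a minimizer and $\psi > 0$ its first Neumann eigenfunction. Write $-sw' = uT$, with $0 \leq u \leq 1$. Extend
$u$ by zero and $\psi$ by a constant beyond $\sigma$. Since $T/s$ is the average of $2\cosh w$ over $[0,s]$, the equation $w' = -uT/s$ is a regular
Volterra equation, whose solution depends smoothly on $(w(0),u) \in \RR \times L^\infty$.

Keeping $\psi$ fixed, vary $\sigma$ and $w(0)$ freely, and vary $u$ in the directions $\delta u = \tilde u - u$, $0 \leq \tilde u \leq 1$. The resulting
first variations $(\delta M, \delta I, -\delta T)$ of $M(\sigma)$, $I$ and $-T(\sigma)$ form a convex subset of $\RR^3$ which misses the open negative
octant. Hence there are $\lambda_0, \lambda_1, \lambda_2 \geq 0$, not all zero, with
\begin{equation}
\lambda_0\,\delta M + \lambda_1\,\delta I - \lambda_2\,\delta T \geq 0.
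\label{eq:mult}
\end{equation}
If $I(w,\psi) < 0$, that constraint is inactive and we may take $\lambda_1 = 0$. Thus whenever $\lambda_1 > 0$, the function $\psi$ solves (\ref{eq:jacobi}).

Define $p$ and $\zeta$ on $(0,\sigma]$ by the linear system
\begin{equation}
sp' = -u\zeta, \qquad \zeta' = -\eta, \qquad p(\sigma) = \lambda_2, \quad \zeta(\sigma) = 0,
\label{eq:adjoint}
\end{equation}
where
\[
P = \lambda_0 - p - \lambda_1\psi^2, \qquad Q = \lambda_1\psi^2 - p, \qquad \eta = \kappa P - \kappa^{-1}Q, \qquad G = \kappa P + \kappa^{-1}Q.
\]
By Gronwall's inequality, $p = \calO(|\log s|)$ and $\zeta$ is continuous up to $s = 0$. Let $\theta(s)$ be the variation of $T(s)$, so that
$\theta' = (\kappa - \kappa^{-1})\delta w$ and $s\,\delta w' = -u\theta - T\delta u$. The left side of (\ref{eq:mult}) equals
\[
G(\sigma)\,\delta\sigma + \int_0^\sigma (\eta\,\delta w + p\theta')\, ds - p(\sigma)\theta(\sigma)
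= G(\sigma)\,\delta\sigma + \zeta(0)\,\delta w(0) - \int_0^\sigma \frac{\zeta T}{s}\,\delta u\, ds.
\]
We conclude that
\begin{equation}
G(\sigma) = 0, \qquad \zeta(0) = 0, \qquad u = 1 \mbox{ where } \zeta > 0, \qquad u = 0 \mbox{ where } \zeta < 0.
\label{eq:pmp}
\end{equation}
In particular $u\zeta = \zeta_+$, so $p$ is nonincreasing and $p \geq \lambda_2 \geq 0$. It remains to prove that $\lambda_1 > 0$ and that
$\zeta > 0$ on $(0,\sigma)$.

\medskip
{\it Step 3: a Pohozaev identity.} We have $(\zeta_+)' = -u\eta$ a.e. Using (\ref{eq:jacobi}) and (\ref{eq:adjoint}),
\[
sG' = -uT\eta + \zeta_+(\kappa + \kappa^{-1}) - 2\lambda_1 s\psi\psi'(\kappa - \kappa^{-1}) = \left( \zeta_+T + \lambda_1(s\psi')^2 \right)'.
\]
Therefore $Z := sG - \zeta_+T - \lambda_1(s\psi')^2$ satisfies $Z' = G$ and $Z(0) = Z(\sigma) = 0$. Consequently
\begin{equation}
(Z - \zeta)' = 2\kappa P, \qquad (Z + \zeta)' = 2\kappa^{-1}Q,
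\label{eq:poh}
\end{equation}
and both $\kappa P$ and $\kappa^{-1}Q$ have integral zero.

If $\lambda_1 = 0$, then $Q = -p \leq 0$, so $p \equiv 0$ and $\lambda_2 = 0$; then $P = \lambda_0$ vanishes too, a contradiction. So $\lambda_1 > 0$.
Thus $\psi$ solves (\ref{eq:jacobi}), and $R := -s\psi'/\psi > 0$ on $(0,\sigma)$ by (\ref{eq:decr}). It follows that $P$ is strictly increasing, and
(\ref{eq:poh}) gives
\begin{equation}
Z < \zeta \quad \mbox{on } (0,\sigma).
\label{eq:Z}
\end{equation}

\medskip
{\it Step 4: positivity of $\zeta$.} Differentiating $\eta$,
\begin{equation}
-s\zeta'' = -uTG + \zeta_+(\kappa - \kappa^{-1}) + 2\lambda_1R\psi^2(\kappa + \kappa^{-1}) \quad \mbox{a.e.}
\label{eq:concave}
\end{equation}
On a component of $\{\zeta < 0\}$ the first two terms vanish, so $\zeta$ would be concave, negative, and zero at both endpoints. This is impossible,
so $\zeta \geq 0$.

Suppose that $\zeta(s_0) = 0$ with $0 < s_0 < \sigma$, and evaluate all quantities at $s_0$. Since $\zeta$ has a minimum there, $\eta = 0$, and $\zeta$
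is not strictly concave in any neighbourhood. As $0 \leq u \leq 1$, (\ref{eq:concave}) then forces
\[
2\lambda_1R\psi^2(\kappa + \kappa^{-1}) \leq TG.
\]
We have two upper bounds for $G$. From $\eta = 0$ and $p \geq 0$ we get $G = 2\kappa^{-1}Q \leq 2\lambda_1\kappa^{-1}\psi^2$, and from (\ref{eq:Z}) we get
$s_0G < \lambda_1R^2\psi^2$. These give
\[
R(1+\kappa^2) \leq T \qquad \mbox{and} \qquad 2s_0(\kappa + \kappa^{-1}) < TR,
\]
respectively. Eliminating $R$,
\begin{equation}
T^2 > 2s_0\kappa^{-1}(1+\kappa^2)^2 > 2s_0\kappa^{-1} + 4y.
\label{eq:zero}
\end{equation}

Since $T = \calO(s)$, this fails for small $s_0$, so we may take $s_0$ to be the first zero of $\zeta$ in $(0,\sigma)$. By (\ref{eq:pmp}), $w$ is exact on
$[0,s_0]$. Combining (\ref{eq:zero}) with (\ref{eq:exact}) yields
\[
M - N > 3y \geq 3(1 - \tfrac12M)(M-N).
\]
Since $y > 0$, this implies $M > 4/3$, whereas $M \leq 5/4$. Hence $\zeta > 0$ on $(0,\sigma)$, and $u \equiv 1$.
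\end{proof}

\begin{proposition}
\label{pr:oneD}
Let $w$ be a profile on $[0,\sigma)$, $\sigma \leq \infty$, with $T(s) \to \infty$ as $s \to \sigma$.
\begin{itemize}
\item[i)] If $I(w,\psi) < 0$ for some $\psi$ with compact support in $[0,\sigma)$, then $M(\sigma) > M_*$.
\item[ii)] If $\kappa(0) = a$, then $2\pi M(\sigma) \geq m(E_a)$.
\end{itemize}
\end{proposition}
\begin{proof}
i) For each $\ell$, some truncation of $w$ lies in $\calP_\ell$. The minimizer in $\calP_\ell$ is an initial piece of the profile of some $E_{a_\ell}$, on
which $T$ reaches $\ell$. Along a subsequence, $a_\ell \to a$ as $\ell \to \infty$, and these pieces eventually contain any given compact subinterval of
$[0,\sigma_a)$. Passing to the limit, $m(E_a) \leq 2\pi M(\sigma)$, and $E_a$ has a bounded positive Jacobi field. This field lies in $L^2$, so $E_a$ is
marginal and $a = a_*$. Thus $M(\sigma) \geq M_*$.

To get strict inequality, put $b = 1 - \e$, $c = 1 + \e\kappa(0)^2$, and define
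\[
\tilde\kappa(\tilde s) = \sqrt{b/c}\;\kappa(s), \qquad \tilde s = \sqrt{bc}\; s.
\]
This replaces $M$ and $N$ by $bM$ and $cN$, and leaves $sw'$ unchanged. Since $M \leq \kappa(0)^2N$, the function $T$ does not decrease, so we again have a
profile. It satisfies the hypothesis for small $\e > 0$, and so $(1-\e)M(\sigma) \geq M_*$.

ii) Minimize $M(\sigma)$ among profiles on compact intervals with $\kappa(0) = a$ and $T(\sigma) \geq \ell$. A minimizer exists as in Step 1. Steps 2 and 3
apply with $\lambda_1 = 0$ as far as (\ref{eq:poh}), except that $\zeta(0)$ need not vanish. The equation $G(\sigma) = 0$ shows that $\lambda_2 > 0$, so
$Q = -p < 0$, and by (\ref{eq:poh}),
\[
Z + \zeta > 0 \quad \mbox{on } [0,\sigma).
\]
In particular $\zeta(0) > 0$. As before, (\ref{eq:concave}) shows that $\zeta \geq 0$. At an interior zero we would have $\eta = 0$ and
$Z + \zeta = sG = 2s\kappa^{-1}Q < 0$, which is false. So the minimizer is exact. Now let $\ell \to \infty$.
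\end{proof}

\section{Symmetrization and the stability theorem}
Let $D$ be a minimal disc with $0 < m(D) < \infty$. The metric $\wh g = \kappa g$ is flat, with cone angles greater than $2\pi$ at the zeros of $q$.
Since the logarithm of its conformal factor is subharmonic on $\DD$, every relatively compact domain $\Omega$ with smooth boundary satisfies
\begin{equation}
\mathrm{Length}_{\wh g}(\del\Omega)^2 \geq 4\pi\, \mathrm{Area}_{\wh g}(\Omega),
\label{eq:isop}
\end{equation}
with equality only if $(\Omega,\wh g)$ is isometric to a Euclidean disc \cite{Hu}. (The general case reduces to the simply connected one by filling in
holes and summing over components.) This is the only use of simple connectivity in the symmetrization.

Let $2\pi\sigma \leq \infty$ be the total area of $\wh g$. We shall rearrange a function $f$ which is either $\log\kappa$ or a ground state of $L$. In both
cases, for $\inf f < c < \max f$ the set $\{f \geq c\}$ is compact and $f$ is real analytic and nonconstant near it. So the level sets have measure zero, and
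only finitely many critical values exceed $c$. Let $2\pi s(c)$ be the $\wh g$-area of $\{f > c\}$, and let $f^\sharp$ be the inverse function of $s(c)$,
defined on $[0,\sigma)$. At a regular value, (\ref{eq:isop}), the Cauchy--Schwarz inequality and the coarea formula give
$8\pi^2s \leq -2\pi s'(c)\int_{f=c}|\nabla f|$, that is,
\begin{equation}
\int_{f = c} |\nabla f| \geq -4\pi s\,(f^\sharp)'(s).
\label{eq:flux}
\end{equation}
The left side is conformally invariant, so it may be computed with either $g$ or $\wh g$.

\begin{lemma}
\label{le:rearr}
The function $w = (\log\kappa)^\sharp$ is a profile, with $2\pi M(\sigma) = m(D)$ and $T(s) \to \infty$ as $s \to \sigma$.
\end{lemma}
\begin{proof}
By equimeasurability, $2\pi M$ and $2\pi N$ are the integrals of $\kappa^2\,dA$ and $dA$ over $\{\log\kappa > c\}$. By (\ref{eq:simons}), the left side of
(\ref{eq:flux}) equals $4\pi T$. This is (\ref{eq:profile}), and it also shows that $w$ is locally Lipschitz. Finally, $D$ has infinite area.
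\end{proof}

Theorem \ref{th:curv} follows at once from this lemma and Proposition \ref{pr:oneD} ii).

\begin{proof}[Proof of Theorem \ref{th:stab}]
Suppose that $m(D) \leq m(E_*)$ and $\mu(D) \leq 0$. Let $\psi$ be the ground state, and put $\psi_\e = (\psi - \e)_+$. Let $d(\e) \geq 0$ be the integral over
$c > \e$ of the difference between the two sides of (\ref{eq:flux}), for $f = \psi$. The coarea formula gives
\[
\int_D |\nabla\psi_\e|^2\, dA = 4\pi\int_0^\sigma s\,(\psi_\e^\sharp)'^{\,2}\, ds + d(\e).
\]
The remaining term in $I_D(\psi_\e)$ is $-2\int (\kappa - \kappa^{-1})\psi_\e^2\, dA_{\wh g}$. Among sets of given $\wh g$-area, the integral of
$\kappa - \kappa^{-1}$ is largest on a superlevel set of $\kappa$. Applying this to the superlevel sets of $\psi_\e^2$, we obtain
\[
4\pi I(w,\psi_\e^\sharp) \leq I_D(\psi_\e) - d(\e).
\]
The left side is nonnegative by Proposition \ref{pr:oneD} i). As $\e \searrow 0$, $d(\e)$ is nondecreasing and $I_D(\psi_\e) \to \mu(D)\int\psi^2\,dA$. Hence
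$\mu(D) = 0$ and $d \equiv 0$.

Thus equality holds in (\ref{eq:flux}) at every regular value of $\psi$. The corresponding superlevel sets are Euclidean discs for $\wh g$, and the
$\wh g$-length of $\nabla\psi$ is constant on each boundary circle. A nested family of circles with constant normal speed is concentric, so $(D,\wh g)$ is an
increasing union of concentric Euclidean discs on which $\psi$ is radial. Then $\kappa - \kappa^{-1} = -\Delta_{\wh g}\psi/2\psi$ is radial as well, and
(\ref{eq:simons}) reduces to (\ref{eq:radial}). So $D$ is congruent to some $E_a$. Since $D$ is marginal, $a = a_*$.
\end{proof}

\section{Minimal surfaces with the same asymptotic boundary}
The boundary curves of the discs in Lemma \ref{le:path} need not be $\calC^1$, so we cannot use the compactness theory of \cite{AM}. We shall instead write
other surfaces as graphs over the end of a given tame disc $D$. All constants in this section can be chosen uniformly for discs which are tamely close to $D$.

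\subsection{The end of a tame disc}
\begin{lemma}
\label{le:end}
The immersion $X$ of a tame disc is proper and extends continuously to $\overline{\DD}$. Injectivity of the boundary map $\gamma$ is an open condition under
tame convergence.

Suppose $\gamma$ is injective, and let $\mathrm{CH}(\gamma)$ be its convex hull. If $x_j \in \mathrm{CH}(\gamma)$ diverges and we move $x_j$ to a fixed point by
isometries, then along a subsequence $D$ converges smoothly with multiplicity one to a totally geodesic plane, and $\mathrm{CH}(\gamma)$ converges to the same
plane. This remains true if $D$ is replaced by a sequence converging tamely to $D$.
\end{lemma}
\begin{proof}
Since $\kappa$ and $|\nabla v|$ tend to zero, there is a compact $\DD' \subset \DD$ outside of which the image of any $g_0$-geodesic has curvature at most $1/2$
in $\HH^3$. Such curves are uniform quasigeodesics. Applied to the radii, this shows that $X$ is proper and extends continuously, and that $\gamma$ varies
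continuously in $\calC^0$ under tame convergence. Applied to geodesics which miss $\DD'$, it shows that $\gamma$ is injective on arcs of a definite length.
Openness follows.

Now let $\gamma$ be injective. A geodesic which meets $\DD'$ is a bounded distance from two radii making a definite angle. Their images are quasigeodesic
rays whose endpoints are a definite distance apart. So the images of all geodesics are uniform quasigeodesics, and $X$ is a quasi-isometric embedding. Every
point of $\mathrm{CH}(\gamma)$ is a bounded distance from a geodesic with endpoints on $\gamma$. By the Morse lemma, $x_j$ is therefore a bounded distance from
some $X(z_j)$, and $z_j \to \del\DD$. Recentred at $z_j$, the maps $X$ subconverge to an isometric embedding of $\HH^2$. Since they are uniformly quasi-isometric,
no other sheets appear in the limit, and the boundary curves converge to the boundary circle of this plane. Hence so do their hulls.
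\end{proof}

For the rest of this section, $D$ is embedded and $\gamma$ is injective. Let $\tau$ be the signed normal distance from $D$. Fix a small $\e > 0$, and let $\calN$
be the closed $\e$-neighbourhood of $\mathrm{CH}(\gamma)$, which is convex. By Lemma \ref{le:end}, for large $r_0$ the normal exponential map embeds
\[
\calT = \{r \geq r_0,\ |\tau| \leq 2\e\},
\]
the set $\calN \setminus \calT$ is bounded, and $\calN$ misses the faces $|\tau| = 2\e$. The level sets of $\tau$ have area element
$(\cosh^2\tau - \kappa^2\sinh^2\tau)\,dA \geq dA$, so the projection $\calT \to D$ does not increase area.

Put $h = 2\e e^{-3(r-r_0)/2}$. For a constant $c \geq 0$, the mean curvature of the graph $\tau = h+c$ is $L(h+c) + \calO((h+c)^2)$. By (\ref{eq:barrier}) this
is negative in $\calT$. Thus on a minimal surface in $\calN$, the function $\tau - h$ has no nonnegative interior maximum in $\calT$, and the same holds for
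$-\tau - h$. Both are negative where $r = r_0$. We conclude that
\begin{equation}
|\tau| \leq h \quad \mbox{in } \calT, \mbox{ strictly at interior points},
\label{eq:trap}
\end{equation}
in each of the following cases. The first is a compact minimal surface in $\calN$ with boundary in $\{|\tau| \leq h\}$. The second is a properly immersed minimal
surface with limit set in $\gamma$; this lies in $\mathrm{CH}(\gamma)$ by the maximum principle, so $\tau \to 0$ at infinity by Lemma \ref{le:end}.

Call a minimal disc $D'$ a {\it companion} of $D$ if, outside a compact set, it is the graph $\tau = f$ over some $\{r > r_1\}$, where $f$ and all its derivatives
are $\calO(e^{-3r/2})$. The following is a relative form of (\ref{eq:AM}) and of \cite[Proposition 5.1]{AM}.

\begin{lemma}
\label{le:area}
Let $m(D) < \infty$ and let $D'$ be a companion of $D$. If $D_\rho$ and $D'_\rho$ are the compact parts cut off by $\{r = \rho\}$, then
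\[
\lim_{\rho\to\infty} \left( \Area(D'_\rho) - \Area(D_\rho) \right) = m(D) - m(D').
\]
In particular, if $D$ is area minimizing then $m(D') \leq m(D)$.
\end{lemma}
\begin{proof}
By the decay of $f$, the limit exists, and the total geodesic curvatures of $\del D_\rho$ and $\del D'_\rho$ differ by $\calO(e^{-\rho/2})$. Now subtract the
Gauss--Bonnet formul\ae\ of these two discs. For the last assertion, note that the strip between the two boundary curves has area $\calO(e^{-\rho/2})$.
\end{proof}

\subsection{Existence and persistence of a second disc}
The next result is closely related to \cite[Theorem 1.1]{HLS}. We give a proof because we need to control the end of the new disc.

\begin{proposition}
\label{pr:second}
Suppose that a properly immersed minimal surface $Y$, with limit set in $\gamma$, is not contained in $D$. Then $D$ has a stable companion $D'$ disjoint from $D$.

If $D_j \to D$ tamely and $D_j'$ are companions of $D_j$ obtained in this way, then a subsequence of the $D_j'$ converges smoothly to a companion of $D$. If this
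limit is $D$ itself, then $D_j'$ is a normal graph over $D_j$ of a function tending to zero in $\calC^{2,\alpha}$.
\end{proposition}
\begin{proof}
We use the following case of a theorem of Meeks and Yau \cite[Theorem 1]{MY}. Let $W$ be a component of the complement of finitely many properly immersed minimal
surfaces in a closed geodesic ball. If a smooth Jordan curve in $W$ lies on the boundary sphere and is contractible in $W$, then it bounds a disc of least area
in $W$, and this disc is embedded, minimal and stable.

We may assume that $Y$ is connected and contains a point $x$ on the positive side of $D$. By (\ref{eq:trap}), the graph $\Gamma$ of $h$ is disjoint from $Y \cup D$.
Its boundary circle lies outside $\calN$. The complement of $\calN$ is homeomorphic to $(S^2 \setminus \gamma) \times \RR$, so this circle is contractible there.

Let $B_n$ be concentric balls exhausting $\HH^3$. The radial curves in $\Gamma$ have small curvature, so for large $n$ each crosses $\del B_n$ once, transversally.
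Thus $\Gamma \cap \del B_n$ is a Jordan curve lying over the boundary of a disc $U_n \subset D$. Let $\Sigma_n$ be a least area disc which it bounds in
$B_n \setminus (Y \cup D)$. The area element of $\Gamma$ is $(1 + \calO(h^2))\,dA$. Comparing with $\Gamma \cap B_n$, capped off by a fixed disc, gives
\begin{equation}
\Area(\Sigma_n) \leq \Area(U_n) + C.
\label{eq:areabound}
\end{equation}

By convexity $\Sigma_n \subset \calN$, so (\ref{eq:trap}) applies. By Schoen's estimate for stable surfaces \cite{Sc}, $\Sigma_n$ has uniformly bounded curvature away
from its boundary. Hence there is an $r_1$ such that, for each $r_2$ and all large $n$, the part of $\Sigma_n$ over $\{r_1 \leq r \leq r_2\}$ is a covering of this
annulus with small slope. The projection of $\Sigma_n \cap \calT$ has degree one over $U_n \cap \{r > r_1\}$ and does not increase area. By (\ref{eq:areabound}), any
additional sheets, together with the part of $\Sigma_n$ not lying over $\{r > r_1\}$, have total area bounded independently of $n$ and $r_2$.

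Taking $r_2$ large, we see that there is exactly one sheet. The curve over $\{r = r_1\}$ then bounds a subdisc of $\Sigma_n$ with bounded area and curvature. So a
subsequence converges smoothly to a stable minimal disc $D'$, which is a graph over $\{r > r_1\}$. By (\ref{eq:trap}) and Schauder estimates, it is a companion.

Since $D'$ lies weakly on one side of $D$, it is either disjoint from $D$ or equal to it. Suppose that $D' = D$. Then the properly embedded plane
$\Sigma_n \cup (\Gamma \setminus B_n)$ lies in an arbitrarily thin tubular neighbourhood of $D$ for large $n$. Hence $x$ is on the same side of this plane as the
distant points above $\Gamma$, while the distant points of $Y$ lie below $\Gamma$. This is impossible, since $Y$ is connected and unbounded and misses the plane.

The constants $r_0$, $r_1$ and $C$ are uniform for the $D_j$, so the same compactness argument applies to the $D_j'$. The last assertion follows from smooth convergence
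on compact sets together with the uniform bound (\ref{eq:trap}).
\end{proof}

\begin{lemma}
\label{le:persist}
Let $D'$ be a strictly stable companion of $D$, and let $D_j \to D$ tamely. Then for large $j$ there are properly immersed minimal discs with the same limit sets as the
$D_j$ which converge locally smoothly to $D'$.
\end{lemma}
\begin{proof}
Parametrize $D'$ by a map $X': \DD \to \HH^3$ which is the graph parametrization near infinity. Let $F, F_j: \DD \to \mathrm{Isom}(\HH^3)$ be the orthonormal frames of $D$
and $D_j$ determined by the coordinate $z$. Their Maurer--Cartan forms are expressed in terms of the data $(q,v)$ and $(q_j,v_j)$. They are therefore bounded with respect
to $g_0$, and converge uniformly with all derivatives. The map $F^{-1}X'$ is bounded with all derivatives.

Set $X_j' = F_jF^{-1}X'$. This map is a bounded distance from $X_j$, and its fundamental forms converge to those of $X'$ uniformly with all derivatives. Since the Jacobi
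operator of $D'$ is an isomorphism $\calC^{2,\alpha} \to \calC^{0,\alpha}$, the implicit function theorem gives minimal normal graphs over the $X_j'$, of height tending to zero.
\end{proof}

\section{The uniqueness theorem}

\subsection{Proof of uniqueness}
Let $m(D) \leq m(E_*)$. By Theorem \ref{th:stab}, $D$ is stable, so Lemma \ref{le:path} provides a family $D_t$, with boundary maps $\gamma_t$. Let $S$ be the set of
$t \in [0,1]$ such that $D_t$ is embedded, $\gamma_t$ is injective, and $D_t$ contains every properly immersed minimal surface with limit set in $\gamma_t$. By the maximum
principle, $0 \in S$. Anderson's theorem \cite{An2} provides an area minimizing boundary asymptotic to any Jordan curve, so $D_t$ is area minimizing for $t \in S$. We
must show that $1 \in S$.

\medskip
{\it Openness.} Let $t \in S$, $t < 1$. By Lemma \ref{le:end}, the first two conditions persist for nearby parameters. If the third fails along a sequence $t_j \to t$, then
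Proposition \ref{pr:second} gives companions $D_j' \neq D_{t_j}$. Their limit must be $D_t$, so they are graphs over $D_{t_j}$ of functions tending to zero in
$\calC^{2,\alpha}$. Since $D_t$ is strictly stable, this contradicts the uniqueness in the implicit function theorem.

\medskip
{\it Limits are embedded and minimizing.} Let $t_j \in S$ and $t_j \to t$. Recall that a sequence of area minimizing boundaries in $\HH^3$ subconverges, together with its
area measures, to an area minimizing boundary, and that this limit is smooth and embedded with density one \cite{Si}. The immersions $X_{t_j}$ are uniformly proper and converge
to $X_t$. It follows that $X_t$ is an embedding and $D_t$ is area minimizing.

If $\gamma_t$ were not injective, two distinct radii would have images with the same ideal endpoint. Recentre at points diverging along one of them. Both curves subconverge
to geodesics, and these coincide since they are a bounded distance apart. Disjoint pieces of $D_t$ around the two radii converge to planes containing this geodesic. We
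obtain a limit of area minimizing boundaries with density at least two, which is impossible.

\medskip
{\it Closedness.} With $t_j \to t$ as above, suppose that $t \notin S$. Proposition \ref{pr:second} gives a companion $D'$ disjoint from $D_t$. Since $D_t$ is area minimizing,
Lemma \ref{le:area} shows that
\[
m(D') \leq m(D_t) \leq t^2 m(E_*).
\]
If $D'$ were strictly stable, Lemma \ref{le:persist} would contradict $t_j \in S$. By Theorem \ref{th:stab}, the only other possibility is that $t = 1$ and $D'$ is congruent
to $E_*$. Hence $[0,1) \subset S$, and it remains to exclude this case.

\medskip
{\it The borderline case.} First let $D = E_*$, with boundary $\gamma_*$ and centre $o$. Let $\mathcal G$ be the group of isometries which preserve $\gamma_*$. The orbit of $o$
is bounded: otherwise, by Lemma \ref{le:end}, a limit of recentred copies of $E_*$ would lie in a plane. So $\mathcal G$ has a fixed point, and since $\Phi_0 \in \mathcal G$,
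this point is $o$. But $D' = \Phi(E_*)$ for some $\Phi \in \mathcal G$. Thus $o \in D'$, although $D'$ is disjoint from $E_*$. This proves the assertion for $E_*$.

For general $D$, if $D'$ were congruent to $E_*$, then what we have just proved would give $D \subset D'$, again a contradiction. This completes the proof of the first part
of Theorem \ref{th:main}. \hfill $\Box$

\subsection{Sharpness}
Let $a > a_*$ be close to $a_*$. By Lemma \ref{le:end}, $E_a$ is embedded and its boundary is a Jordan curve. Let $Y_a$ be an area minimizing boundary asymptotic to this curve.
Since $E_a$ is unstable, $Y_a \neq E_a$.

The surfaces $Y_a$ satisfy (\ref{eq:trap}) uniformly and separate the two sides of $\calT$. As $a \searrow a_*$, any limit is therefore a nonempty area minimizing boundary with
limit set in $\gamma_*$, and so equals $E_*$. The convergence is smooth with multiplicity one. As in Proposition \ref{pr:second}, it follows that $Y_a$ is a companion of $E_a$,
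and is the graph over $E_a$ of a function $f_a \not\equiv 0$ which tends to zero and has uniform decay. By Lemma \ref{le:area} and dominated convergence,
$m(Y_a) - m(E_a) \to 0$, so $\calA(Y_a) \to \calA_*$.

The disc $\Phi_0(Y_a)$ is also area minimizing, with the same boundary. Suppose it equals $Y_a$ along a sequence $a \searrow a_*$, so that $f_a(iz) = -f_a(z)$. The function $f_a$
solves a linear equation whose coefficients converge uniformly to those of the Jacobi operator of $E_*$. By the maximum principle, $|f_a|$ attains its maximum in a fixed compact
set. Hence $f_a/\max|f_a|$ subconverges to a nonzero bounded Jacobi field on $E_*$ which changes sign. This is impossible, since such a field lies in $L^2$ and must be a multiple
of the ground state. So $Y_a \neq \Phi_0(Y_a)$, and Theorem \ref{th:main} is proved. \hfill $\Box$

\subsection{Conditions on the boundary curve}
\begin{proof}[Proof of Corollary \ref{co:curve}]
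In each case it suffices to find a minimal disc $D$ with boundary $\gamma$ and $\calA(D) \geq \calA_*$.

i) By \cite[\S 4]{AM}, the map taking a properly embedded $\calC^{3,\alpha}$ minimal disc to its boundary curve is proper and has degree one. So $\gamma$ bounds such a disc $D$.
By \cite[Proposition 5.1]{AM}, area minimizing surfaces have the least renormalized area among minimal surfaces of this regularity with a given boundary. Thus
$\calA(D) \geq \underline{\calA}(\gamma)$.

ii) Every Jordan curve bounds a properly embedded minimal disc $D$ \cite[Theorem 3.1]{HLS}. Martino \cite[Theorem 1.3]{Mar} has proved that every properly embedded minimal surface
bounded by a Weil--Petersson curve has $\calA \geq -2\pi - \frac13{\mathcal S}(\gamma)$. Here $\mathcal S$ is the universal Liouville action, which is $\pi$ times the Loewner
energy \cite{Wa}. Hence $\calA(D) \geq -4\pi > \calA_*$.
\end{proof}

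We end with two comments on the scope of these results. The pair of circles in \cite{GO}, \cite{Za} has $\underline{\calA} = -4\pi > \calA_*$, so part i) of the corollary does not
extend to disconnected curves. For connected $\calC^{3,\alpha}$ curves, it shows that every area minimizing surface of positive genus has $\calA < \calA_*$. We do not know whether
this bound also holds for minimal surfaces of positive genus with connected boundary which are not minimizing.

\end{document}
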